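\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{pr}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Cb}{\mathbb{C}^{\flat}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\Ob}{\mathcal{O}^{\flat}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Es}{\mathfrak{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ainf}{A_{\mathrm{inf}}}
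\newcommand{\et}{\text{\'et}}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Ramification breaks of mod $p$ crystalline representations]{Ramification breaks of mod $p$ crystalline representations: exact range and Hodge polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be an absolutely unramified $p$--adic field. For all $p$ and $i$, we determine which numbers occur as the largest upper ramification break of a mod $p$ crystalline representation of $G_K$ with Hodge--Tate weights in $[-i,0]$. If $2i\geq p-1$, they are the rational numbers between $0$ and $\min_{s\geq0}\big(s+\frac{i}{p^s(p-1)}\big)$. If $2i<p-1$, they lie in a Cantor set and are described by their digits in base $p$. The same restrictions hold for $\mathrm{H}^i_{\et}(\mathscr{X}_{\CC},\FF_p)$, where $\mathscr X$ is smooth and proper over $\oh_K$. For reductions of crystalline lattices we also replace $i$ by an invariant of the Hodge polygon, which can be much smaller and is optimal up to an additive error $p+3$.
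\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p$ and a perfect field $k$ of characteristic $p$. Put $K=W(k)[1/p]$, and let $\CC$ be its completed algebraic closure. This paper is about how wildly the Galois group $G_K$ can act on a mod $p$ representation of crystalline origin. Following \v{C}oupek \cite{Cou2}, we fix an integer $i\geq1$ and consider two classes of finite $\FF_p[G_K]$--modules $T$:
\begin{enumerate}[(a)]
\item (abstract) subquotients, killed by $p$, of crystalline lattices with weights in $[-i,0]$;
\item (geometric) subquotients of $\mathrm{H}^i_{\et}(\mathscr{X}_{\CC},\FF_p)$, for smooth proper $p$--adic formal schemes $\mathscr X/\oh_K$.
\end{enumerate}
A crystalline lattice is a stable $\ZZ_p$--lattice in a crystalline representation. Its weights are the Hodge--Tate weights, and $\ZZ_p(1)$ has weight $1$.

Let $G_K^t$ be the ramification groups in the upper numbering of \cite{Serre}. The \emph{break} of $T$ is the rational number
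$$\br(T)=\inf\{t>0 : G_K^t\text{ acts trivially on }T\}.$$
The main theorem of \cite{Cou2} says that in both cases
\begin{equation}\label{eq:Coupek}
\br(T)\leq\alpha+\max\Big\{0,\ \frac{ip}{p^\alpha(p-1)}-\frac1{p-1}\Big\},
\end{equation}
with $\alpha$ the least integer such that $p^\alpha>ip/(p-1)$. We replace this inequality by the list of all possible values. Define
$$\Phi(c)=\min_{s\in\ZZ_{\geq0}}\Big(s+\frac{c}{p^s}\Big)\qquad(c\geq0).$$
This function is strictly increasing, equals $c$ for $c\leq p/(p-1)$, and grows like $\log_pc$. Let $\cD_i$ be the set of rational numbers $0\leq x<i/(p-1)$ such that the base $p$ digits of the fractional part of $x$ are all $\leq 2i$, and infinitely many of them are $<2i$. As usual, expansions do not end in an infinite string of digits $p-1$. So the digit condition is empty when $2i\geq p-1$.

\begin{thm}[Theorem~\ref{thm:range}]\label{thm:A}
The nonzero breaks of the representations of class \textup{(a)} are exactly the numbers
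$$\Phi\Big(\frac{i}{p-1}-x\Big),\qquad x\in\cD_i.$$
Every nonzero break of a representation of class \textup{(b)} is one of these numbers.
\end{thm}

In particular $\br(T)\leq\Phi(i/(p-1))$ in both cases. This bound is attained in class (a), and it is strictly smaller than \eqref{eq:Coupek} for all $p$ and $i$. For $2i\geq p-1$ every smaller positive rational number is a break as well. For $2i<p-1$ the closure of the set of breaks has measure zero.

No better statement about class (a) is possible in terms of $i$ alone. Our second result lowers the bound by using all the weights. For integers $h=(h_1\geq\dots\geq h_d)$, let $h_m^+$ be the mean of the $m$ largest entries and $h_n^-$ the mean of the $n$ smallest, and put
$$w(h)=\min_{1\leq m,n\leq d}\Big(h_m^+-h_n^-+\frac{p(m+n-2)}{2}\Big).$$
A crystalline lattice has \emph{type $\leq h$} if its weights are $-h'_1,\dots,-h'_d$ with $h'\preceq h$ in the dominance order. Equivalently, its Hodge polygon lies on or above that of $h$ and has the same endpoints.

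\begin{thm}[Theorems~\ref{thm:polygon} and~\ref{thm:nearsharp}]\label{thm:B}
If $T$ is a subquotient, killed by $p$, of a crystalline lattice of type $\leq h$, then
$$\br(T)\leq\Phi\Big(\frac{w(h)}{p-1}\Big).$$
If $w(h)\geq p+3$, then over some finite unramified extension of $\QQ_p$ there is such a $T$ with $\br(T)>\Phi\big(\frac{w(h)-p-3}{p-1}\big)$.
\end{thm}

Writing $|h|=\sum_j(h_j-h_d)$, one has $w(h)\leq\min\{h_1-h_d,\ p(d-1),\ \sqrt{2p|h|}\}$; see Remark~\ref{rem:compare}. For example, weights $(-i,0,\dots,0)$ in any dimension give $\br(T)\leq\frac12\log_pi+O(1)$, whereas every bound depending only on $i$ is at least $\log_pi-O(1)$.

Bounds of this kind begin with Fontaine's work on finite flat group schemes \cite{Fon85}, where the bound $i/(p-1)$ is conjectured for the present setting. For $i<p-1$ it was proved by Fontaine \cite{Fon93} and Abrashkin \cite{Abr15}. Abrashkin \cite{Abr89} also described the representations of class (a) in the Fontaine--Laffaille range. Hattori \cite{Hat} and Caruso--Liu \cite{CL} treated semistable representations over ramified fields, the latter in all weights and with logarithmic growth in $i$. The geometric case in all degrees is due to \v{C}oupek \cite{Cou1,Cou2}, and for $i\geq p$ his estimate \eqref{eq:Coupek} is the best that we know of in the literature. The digit condition in Theorem~\ref{thm:A} is a wild counterpart of Serre's conjecture on the digits of tame inertia characters \cite{FL,Car}. We do not consider ramified $K$ or $p^n$--torsion, and we do not prove that all the values in Theorem~\ref{thm:A} occur in class (b).

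The proofs use Breuil--Kisin modules in place of the Wach modules of \cite{Cou2}. A mod $p$ Breuil--Kisin module spans a lattice in $T\otimes\Cb$, and we bound $\br(T)$ by the distance between this lattice and $T\otimes\oh_{\Cb}$. The input is a sharpened mod $p$ form of the conditions $(\mathrm{Cr}_s)$ of \cite{Cou1}. It implies that the module is stable under $u\,d/du$, which is the $\mu_p$--equivariance discovered by Bhatt, Gee and Kisin \cite{BGK}. The bound does not require the lattice to be stable under Frobenius. We are therefore free to move the lattice closer to $T\otimes\oh_{\Cb}$, and this gives Theorem~\ref{thm:B}. That step adapts Le Borgne's proof \cite{LeB} of the optimal Ax--Sen--Tate theorem. For the converse statements, we write down Artin--Schreier classes of prescribed break with coefficients in integer--valued polynomials on the Kummer torsor of $-p$, and lift them to characteristic zero.

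Section~\ref{sec:prelim} fixes notation and expresses ramification in terms of discs. Section~\ref{sec:lattices} introduces the lattices that we use. The restrictions on the break are proved in Section~\ref{sec:bound}. Section~\ref{sec:real} constructs representations with prescribed break, and closes with a comparison of bounds and an example.

\section{Preliminaries}\label{sec:prelim}

\subsection{The Kummer tower and the prism $\Es$}
Let $\Cb$ be the tilt of $\CC$, with ring of integers $\Ob$ and maximal ideal $\mm$. Choose compatible $p^s$--th roots $\pi_s$ of $-p$ and compatible primitive $p^s$--th roots of unity. They define elements $u,\varepsilon\in\Ob$. Normalize the valuation $v$ of $\Cb$ by $v(u)=1$, and put $\fa^{\geq c}=\{v\geq c\}$. Then
\begin{equation}\label{eq:eps}
v(\varepsilon^\alpha-1)=p^{1+v_p(\alpha)}/(p-1)\qquad(\alpha\in\QQ_p^\times).
\end{equation}
Let $K_s=K(\pi_s)$, and let $G_\infty$ be the absolute Galois group of $\bigcup_sK_s$. It is also the absolute Galois group of $\cK=k((u))\subset\Cb$. Define $\kappa$ by $g(u)=\varepsilon^{\kappa(g)}u$. It identifies $G_K/G_\infty$ with $\ZZ_p$, on which $g$ acts by $a\mapsto\chi(g)a+\kappa(g)$; here $\chi$ is the cyclotomic character.

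The Breuil--Kisin prism is $\Es=W(k)[[u]]$, with $\varphi(u)=u^p$ and $E=u+p$. It maps to $\ainf=W(\Ob)$ by $u\mapsto[u]$, and $\ainf/E=\oh_\CC$. The element $\xi_0=([\varepsilon]-1)/([\varepsilon^{1/p}]-1)$ is a unit multiple of $E$.

Modulo $E$ we have $\varphi(\xi_0)\equiv p$ and $\varphi(E)\equiv p+(-p)^p$. So $\varphi(\xi_0/E)\equiv1$ modulo $(p,E)$, that is, $(\varepsilon-1)^{p-1}\in u^p(1+u\Ob)$. Hence $u$ has a $(p-1)$--th root $\nu$ with
\begin{equation}\label{eq:nu}
\varepsilon-1\in\nu^p(1+u\Ob),\qquad g(\nu)=\chi(g)\,\varepsilon^{\kappa(g)/(p-1)}\nu .
\end{equation}

Let $T$ be a mod $p$ representation of $G_K$. On $T\otimes\Cb$ the group $G_K$ acts diagonally, and the Frobenius $\varphi$ acts on the second factor. The valuation of a matrix is the least valuation of an entry. The valuation of an element of $T\otimes\Cb$ is the least valuation of a coordinate in an $\FF_p$--basis of $T$. The functor $D(T)=(T\otimes\cK^{\mathrm{sep}})^{G_\infty}$ is an equivalence between mod $p$ representations of $G_\infty$ and \'etale $\varphi$--modules over $\cK$ \cite{Fon90}. For instance, $\nu^j$ times the standard generator of $\FF_p(-j)$ is a basis $\tau_j$ of $D(\FF_p(-j))$, and
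$$\varphi(\tau_j)=u^j\tau_j,\qquad g(\tau_j)=\varepsilon^{j\kappa(g)/(p-1)}\tau_j.$$

Let $M\subset D(T)$ be a $k[[u]]$--lattice with basis $\underline e$. Its \emph{period matrix} $P$ expresses $\underline e$ in a basis of $T$. Define matrices $F$ and $C_g$ by $\varphi(\underline e)=\underline eF$ and $g(\underline e)=\underline eC_g$. If $\varrho(g)$ is the matrix of $g$ on $T$, then
\begin{equation}\label{eq:P}
\varphi(P)=PF,\qquad \varrho(g)\,g(P)=PC_g .
\end{equation}
We say that $M$ has \emph{height $\leq i$} if $F$ and $u^iF^{-1}$ are integral. In that case $v(P)\geq0$ and $v(P^{-1})\geq-i/(p-1)$.

Finally, $\theta$ denotes the derivation $u\,d/du$ of $\cK^{\mathrm{sep}}$. It satisfies $\theta^p=\theta$, its kernel consists of the $p$--th powers, and it acts on $D(T)$ through the second factor.

\subsection{Ramification groups and discs}
Breaks only depend on the action of inertia. So \emph{from here to the end of Section~\ref{sec:bound} we assume that $k$ is algebraically closed}.

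For a finite separable extension $L/K$ with uniformizer $\varpi$ and normalized valuation $v_L$, the Herbrand function is
$$\phi_{L/K}(t)=\frac1{[L:K]}\sum_\sigma\min\{t,\ v_L(\sigma\varpi/\varpi-1)\},$$
summed over the $K$--embeddings $\sigma$ of $L$. It is transitive in towers. For $t>0$, the embedding $\sigma$ is induced by an element of $G_K^{\phi_{L/K}(t)}$ if and only if $v_L(\sigma\varpi/\varpi-1)\geq t$; see \cite[Ch.~IV]{Serre} and \cite[Appendice]{Del}. The same holds over $\cK$. One computes $\phi_{K_s/K}(c)=\min_{j\leq s}(j+c/p^j)$. It follows that $G_\infty$ contains no $G_K^t$, and that $G_K=G_K^{p/(p-1)}G_\infty$. By \cite[\S3.3]{Win}, the upper ramification groups of $\cK$ are
\begin{equation}\label{eq:Win}
G_\infty^c=G_\infty\cap G_K^{\Phi(c)}.
\end{equation}
The last two facts give the following lemma, for any perfect $k$.

\begin{lem}\label{lem:small}
On representations of break $<p/(p-1)$, restriction to $G_\infty$ is fully faithful and preserves the break.\qed
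\end{lem}

We detect ramification on discs, in the spirit of Abbes and Saito \cite{AS}. Let $\cL=k((\varpi))$ be a finite Galois extension of $\cK$, and let $R=\Ob[[X]][1/u]$. For $y=y(\varpi)\in\cL$ put $\tilde y=y(\varpi(1+X))\in R$. The map $y\mapsto\tilde y$ is a ring homomorphism, and $\tilde y\in y(1+X\Ob[[X]])$. Put
$$S=\tilde u/u-1,\qquad X_g=g(\varpi)/\varpi-1\quad(g\in G_K).$$
For rational $c>0$, let $r_c=\phi_{\cL/\cK}^{-1}(c)/[\cL:\cK]$, and let $v_c(\sum a_nX^n)=\min_n(v(a_n)+nr_c)$ be the corresponding Gauss valuation on $R$. The ring $\{v_c\geq0\}/\{v_c>0\}$ is a polynomial ring in one variable over $k$.

\begin{lem}\label{lem:disc}
\begin{enumerate}[(1)]
\item The series $S$ is a unit of $\Ob[[X]]$ times $\prod_\sigma(X-X_\sigma)$, where $\sigma$ runs over the wild inertia group of $\cL/\cK$. We have $v_c(S)=c$. If $\Gal(\cL/\cK)^c=1$, only the linear term of $S$ has $v_c$--value $c$.
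\item If $y\neq0$ lies in a Galois subextension $\cL_0/\cK$ of break $c_0<c$, then $v_c(\tilde y/y-1)\geq c-c_0$.
\item If $g\in G_K^{\Phi(c)}$, then $v(X_g)\geq r_c$, and $g(y)=\tilde y(X_g)$ for $y\in\cL$. In particular $v(\varepsilon^{\kappa(g)}-1)\geq c$.
\item If $z\in R$, $z(0)\in\FF_p$ and $v_c(z^p-z)>0$, then $v_c(z-z(0))>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\varpi_0$ be a uniformizer of a subextension $\cL_0$. Modulo $\mm$, the series $\tilde\varpi_0/\varpi_0-1$ equals $(1+X)^{[\cL:\cL_0]}-1$. Its Weierstrass degree is therefore the order of the wild inertia group of $\cL/\cL_0$, and it vanishes at $X_\sigma$ for each $\sigma$ in that group. This determines its factorization. Transitivity of $\phi$ then gives
$$v_c(\tilde\varpi_0/\varpi_0-1)=\phi_{\cL_0/\cK}^{-1}(c)/[\cL_0:\cK].$$
For $\cL_0=\cK$ we obtain (1), because $\Gal(\cL/\cK)^c=1$ means that $v(X_\sigma)<r_c$ for all $\sigma\neq1$. In (2), the series $\tilde y/y-1$ is a multiple of $\tilde\varpi_0/\varpi_0-1$ in $\Ob[[X]]$, and $\phi^{-1}_{\cL_0/\cK}$ has slope $[\cL_0:\cK]$ beyond $c_0$.

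For (3) we use the $G_K$--equivariant isomorphism $\Ob/u^{p^s}\simeq\oh_\CC/p$ given by $y\mapsto(y^{1/p^s})^\sharp$. It divides valuations by $p^s$ and maps $k[[u]]$ onto $\oh_{K_s}/p$. Lift the image of the minimal polynomial of $\varpi$ to an Eisenstein polynomial over $K_s$. For large $s$, Hensel's lemma shows that the roots of the lift are congruent modulo $p^{1/2}$ to the images of the conjugates of $\varpi$. Let $\varpi_s$ be the root corresponding to $\varpi$, and $L_s=K_s(\varpi_s)$. For large $s$ we get $\phi_{L_s/K_s}=\phi_{\cL/\cK}$ and $\phi_{K_s/K}(c)=\Phi(c)$. Hence $g(\varpi_s)/\varpi_s-1$ has $p$--adic valuation at least $r_c/p^s$. Once $(r_c+1)/p^s<1/2$, this gives $v(X_g)\geq r_c$. The formula for $g(y)$ holds because $g$ is continuous and $k$--linear. Also $\varepsilon^{\kappa(g)}-1=S(X_g)$.

In (4), $z^p-z=\prod_{j\in\FF_p}(z-j)$, and the factors with $j\neq z(0)$ have $v_c\leq0$.
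\end{proof}

\section{Stratified lattices}\label{sec:lattices}

Let $\Es^{(\bullet)}$ be the \v{C}ech nerve of $\Es$ in the absolute prismatic site of $W(k)$. We use the following description \cite[Example~2.6]{BS23}, \cite[\S2]{MW}. Let $u,u'\in\Es^{(1)}$ be the two images of $u$. Then $\Es^{(1)}$ is topologically generated, as a $\delta$--algebra over $\Es$, by
$$z=(u'-u)/E=E(u')/E(u)-1.$$
The structure maps $\Es\to\Es^{(n)}$ are $(p,E)$--completely flat. The ring $\Es^{(1)}/E$ is the completed divided power polynomial algebra on $z$ over $W(k)$, and $\Es^{(2)}/E$ is the analogous algebra in two variables. For $g\in G_K$, let $f_g\colon\Es^{(1)}\to\ainf$ be the map of prisms with $u\mapsto[u]$ and $u'\mapsto[g(u)]$.

\begin{deff}
A lattice $M\subset D(T)$ is \emph{stratified} if it has a descent datum with respect to $\Es^{(\bullet)}/p$ whose matrix $C\in\GL_d(\Es^{(1)}/p)$ satisfies $f_g(C)=C_g$ for all $g\in G_K$. We do not require $M$ to be stable under $\varphi$.
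\end{deff}

\begin{prop}\label{prop:exist}
\begin{enumerate}[(1)]
\item If $\Lambda$ is a crystalline lattice of type $\leq h$, then $D(\Lambda/p)$ contains a stratified lattice with $v(\wedge^nF)\geq nh_n^-$ and $v(\wedge^mF^{-1})\geq-mh_m^+$ for all $m,n$.
\item If $T=\mathrm{H}^i_{\et}(\mathscr{X}_{\CC},\FF_p)$ with $\mathscr X/\oh_K$ smooth and proper, then $D(T)$ contains a stratified lattice of height $\leq i$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) \'Etale realization is an equivalence between prismatic $F$--crystals in vector bundles on $W(k)$ and crystalline lattices \cite[Theorem~5.6]{BS23}. The value on $\Es$ of the crystal attached to $\Lambda$ is Kisin's module $\mathfrak M$. Its Frobenius has elementary divisors $E^{h'_j}$ over $\Es_{(E)}$, where the $-h'_j$ are the weights \cite{Kis}. The minors of the Frobenius matrix and of its inverse lie in $\Es[1/E]$, so they are divisible by the corresponding powers of $E$. Take $M=\mathfrak M/p$.

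(2) Let $M$ be the $i$--th mod $p$ prismatic cohomology group of $\mathscr X$ over $\Es$, modulo torsion. Finiteness, base change and the \'etale comparison \cite[Theorem~1.8]{BS22} make it a lattice in $D(T)$, compatibly with the Galois action; see \cite{Cou1}. Base change along the flat maps $\Es/p\to\Es^{(n)}/p$ gives the descent datum. The height is at most $i$ by \cite[\S7]{LL}. Indeed, Frobenius identifies the Frobenius pullback of the prismatic complex with its $L\eta_E$, and this persists modulo $p$ because the Hodge--Tate cohomology sheaves have no $p$--torsion.
\end{proof}

For $g\in G_{K_s}$, the condition $(\mathrm{Cr}_s)$ of \cite{Cou1} gives $v(C_g-1)\geq p^s+1/(p-1)$. The next result improves this to $p^s+p^s/(p-1)$. For reductions of crystalline lattices, its second part is due to \cite{BGK}, with a different proof.

\begin{prop}\label{prop:Lip}
Let $M$ be stratified. Then
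\begin{enumerate}[(1)]
\item $v(C_g-1)\geq v(\varepsilon^{\kappa(g)}-1)$ for all $g\in G_K$;
\item $\theta(M)\subset M$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) We may assume $s=v_p(\kappa(g))<\infty$. Up to a unit,
$$f_g(z)=[u]\,\frac{[\varepsilon]^{p^s}-1}{E}=[u]\,\big([\varepsilon^{1/p}]-1\big)\prod_{j=1}^s\big([u]^{p^j}+p\big).$$
Put $W_j=W(\fa^{\geq p^j/(p-1)})$. We have $[\varepsilon^{1/p}]-1\in W_0$, and multiplication by either $[u]^{p^j}$ or $p$ maps $W_j$ into $W_{j+1}$. Thus $f_g(z)\in W_{s+1}$, while $f_1(z)=0$. Since $W_{s+1}$ is a closed $\delta$--ideal, $f_g\equiv f_1$ modulo $W_{s+1}$. Now use $C_1=1$ and \eqref{eq:eps}.

(2) Let $\cL$ contain the entries of $P$. For large $c$, choose $g\in G_K^{\Phi(c)}\smallsetminus G_\infty$. It acts trivially on $T$, so Lemma~\ref{lem:disc}(3) gives
$$\frac{C_g-1}{\varepsilon^{\kappa(g)}-1}=P^{-1}\,\frac{\tilde P(X_g)-P}{S(X_g)}.$$
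The left side is integral by (1). As $c\to\infty$ we have $X_g\to0$, and the right side tends to $P^{-1}\theta(P)$, which is the matrix of $\theta$.
\end{proof}

We also need the Sen operator of \cite[\S3.5]{BL} and \cite{MW}, in the following mod $p$ form.

\begin{lem}\label{lem:Sen}
Let $M$ be stratified. There is $\Theta\in\Mat_d(k)$ with the following properties.
\begin{enumerate}[(1)]
\item $C\equiv\sum_nA_nz^{[n]}\pmod u$, where each $A_n$ is a polynomial in $\Theta$.
\item If $\kappa(g)=1$, then $v\big(C_g-1-(\varepsilon-1)\Theta\big)>p/(p-1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $C(z)=\sum A_nz^{[n]}$ modulo $u$, with $A_0=1$, and put $\Theta=A_1$. The cocycle condition reads $C(z_1+z_2+z_1z_2)=C(z_1)C(z_2)$. The coefficient of $z_2$ gives $(1+z)\,dC/dz=C\Theta$, so $A_{n+1}=A_n(\Theta-n)$. This proves (1).

Let $\kappa(g)=1$ and $\eta=f_g(z)$. This element is a unit multiple of $[u]([\varepsilon^{1/p}]-1)$, and it reduces to $\varepsilon-1$ modulo $p$. Since $\eta$ divides $\varphi(\eta)$ and $\ainf/\eta$ has no $p$--torsion, $(\eta)$ is a closed $\delta$--ideal. Lift $C$ to a matrix $\hat C$ over $\Es^{(1)}$ with $f_1(\hat C)=1$. Then $f_g(\hat C)=1+\eta\Theta'$ for a matrix $\Theta'$ over $\ainf$. The image $\bar\eta\in\oh_\CC$ has $p$--adic valuation $p/(p-1)$, so $\bar\eta^{n-1}/n!$ lies in the maximal ideal for $n\geq2$. Expanding $\hat C$ modulo $E$ in divided powers of $z$, we find that $\Theta'$ reduces to $A_1$ modulo the maximal ideal of $\ainf$. This proves (2).
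\end{proof}

\section{Ramification bounds}\label{sec:bound}

A subquotient $\Lambda_1/\Lambda_2$ of a crystalline lattice $\Lambda$ that is killed by $p$ is a subquotient of $\Lambda'/p$, where $\Lambda'=\Lambda_1+p^N\Lambda$ and $N$ is large. So in the abstract case we only need to consider subquotients of reductions of lattices.

\subsection{The spread of a lattice}
The \emph{spread} of a lattice $M\subset D(T)$ is $\rho(M)=-v(P)-v(P^{-1})\geq0$. For a lattice of height $\leq i$ it is at most $i/(p-1)$.

\begin{prop}\label{prop:spread}
If $M\subset D(T)$ is stratified, then $\br(T)\leq\Phi(\rho(M))$.
\end{prop}

\begin{proof}
Put $\rho=\rho(M)$, fix a rational $c>\rho$, and let $\cL$ be the splitting field of $T|_{G_\infty}$. As $\theta^p=\theta$, Proposition~\ref{prop:Lip}(2) shows that $M$ has a basis of eigenvectors of $\theta$. In this basis $\theta(P)=-Pa$, with $a=\diag(a_1,\dots,a_d)$ and integers $0\leq a_j\leq p-1$. Then $Q=Pu^a$ is killed by $\theta$, so its entries are $p$--th powers in $\cL$. Consider
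$$Y=\tilde QQ^{-1}=\tilde P\,(1+S)^aP^{-1}.$$
Each entry $y$ of $Y$ is a series in $X^p$ with coefficients of valuation $\geq-\rho$. For $\sigma$ in wild inertia, $Y(X_\sigma)=\sigma(P)P^{-1}$ has entries in $\FF_p$. So $y^p-y$ is the $p$--th power of a series that has coefficients of valuation $\geq-\rho$ and vanishes at all the $X_\sigma$. By Lemma~\ref{lem:disc}(1) this series is divisible by $S$, and
$$v_c(y^p-y)\geq p(c-\rho)>0.$$
Lemma~\ref{lem:disc}(4) gives $v_c(Y-1)>0$.

Let $g\in G_K^{\Phi(c)}$. By Lemma~\ref{lem:disc}(3) we have $Y(X_g)\equiv1\pmod\mm$, and by \eqref{eq:P}
$$\varrho(g)\,Y(X_g)=P\,C_g\,\varepsilon^{\kappa(g)a}P^{-1}.$$
Proposition~\ref{prop:Lip}(1) gives $v(C_g\varepsilon^{\kappa(g)a}-1)\geq c>\rho$, so the right side is also $1$ modulo $\mm$. Hence $\varrho(g)=1$.
\end{proof}

\subsection{Hodge polygons}
Let $\lambda_1\geq\dots\geq\lambda_d$ be the valuations of the elementary divisors of $P$ over $\Ob$, so that $\rho(M)=\lambda_1-\lambda_d$. We call the differences $\lambda_m-\lambda_{m+1}$ the \emph{gaps} of $M$. We show that large gaps can be shortened. The first lemma is a variant of the computation in \cite{LeB}.

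\begin{lem}\label{lem:Ax}
Let $y\in\mm$, $\vartheta\in k$ and $\gamma>p/(p-1)$. Suppose that $v(\sigma y-y)\geq\gamma$ for all $\sigma\in G_\infty$, and that $v(gy-y+(\varepsilon-1)\vartheta)>p/(p-1)$ for some $g$ with $\kappa(g)=1$. Then $\vartheta=0$ and $v(y)\geq1$.
\end{lem}

\begin{proof}
By Ax's theorem in characteristic $p$ \cite{Ax}, for each $\gamma'<\gamma$ the element $y$ is congruent modulo $\fa^{\geq\gamma'}$ to an element of the perfect closure of $\cK$. So we may assume that $y=\sum y_\alpha u^\alpha$ is a finite sum, with $y_\alpha\in k^\times$ and $0<\alpha\in\ZZ[1/p]$. The term $y_\alpha u^\alpha(\varepsilon^\alpha-1)$ of $gy-y$ has valuation
$$\alpha^*=\alpha+p^{1+v_p(\alpha)}/(p-1).$$
As $v_p(\alpha^*)=v_p(\alpha)$, the numbers $\alpha^*$ are distinct. None equals $p/(p-1)$, since that would force $v_p(\alpha)=1$ and then $\alpha^*>p/(p-1)$. So no cancellation occurs. We conclude that $\vartheta=0$ and that all $\alpha^*>p/(p-1)$. Thus each $\alpha$ is either a positive integer or larger than $1$.
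\end{proof}

\begin{prop}\label{prop:modify}
Let $M$ be stratified, with $m$--th gap $\gamma>p/(p-1)$. Then $D(T)$ contains a stratified lattice whose $m$--th gap is $\gamma-1$ and whose other gaps are those of $M$.
\end{prop}

\begin{proof}
Put $M^\flat=M\otimes_{k[[u]]}\Ob$. Choose a basis $f_1,\dots,f_d$ of $M^\flat$ consisting of scalar multiples of a basis of $T\otimes\Ob$, with $v(f_j)=\lambda_j$. Modulo $\fa^{\geq\gamma}M^\flat$, the span $N$ of $f_1,\dots,f_m$ coincides with $M^\flat\cap(T\otimes\fa^{\geq\lambda_m})$. It is therefore $G_K$--stable modulo $\fa^{\geq\gamma}M^\flat$.

Since $k=\Ob/\mm$, we can choose the basis $\underline e$ of $M$ so that $N$ is spanned by the columns of $\binom{1}{Z}$, with $v(Z)>0$. In blocks of sizes $m$ and $d-m$, stability says that
$$(C_g)_{21}+(C_g)_{22}\,g(Z)\equiv Z\big((C_g)_{11}+(C_g)_{12}\,g(Z)\big)\pmod{\fa^{\geq\gamma}}.$$
For $g\in G_\infty$ this gives $v(gZ-Z)\geq\gamma$. For $\kappa(g)=1$, Lemma~\ref{lem:Sen}(2) turns it into $v(gZ-Z+(\varepsilon-1)\Theta_{21})>p/(p-1)$. By Lemma~\ref{lem:Ax}, $\Theta_{21}=0$ and $v(Z)\geq1$.

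Let $M'$ have the basis $u^{-1}e_1,\dots,u^{-1}e_m,e_{m+1},\dots,e_d$. As $v(Z)\geq1$, the module $M'\otimes\Ob$ has the basis $u^{-1}f_1,\dots,u^{-1}f_m,f_{m+1},\dots,f_d$, so $M'$ has the required gaps. Modulo $p$ we have $u'=u(1+z)$, and $1+z$ is a unit. In the new basis the descent datum has matrix
$$\begin{pmatrix}(1+z)^{-1}C_{11}&uC_{12}\\ u^{-1}(1+z)^{-1}C_{21}&C_{22}\end{pmatrix}.$$
Since $\Theta_{21}=0$, Lemma~\ref{lem:Sen}(1) shows that $u$ divides $C_{21}$. So this matrix is integral, and its determinant is a unit. The cocycle condition persists because $\Es^{(2)}/p$ has no $u$--torsion.
\end{proof}

\begin{thm}\label{thm:polygon}
If $\Lambda$ is a crystalline lattice of type $\leq h$, then $\br(\Lambda/p)\leq\Phi\big(w(h)/(p-1)\big)$.
\end{thm}

\begin{proof}
Take $M$ as in Proposition~\ref{prop:exist}(1), and define the means $\lambda^+_m,\lambda^-_n$ as for $h$. We have $v(\wedge^nP)=n\lambda_n^-$ and $v(\wedge^mP^{-1})=-m\lambda_m^+$. Exterior powers of $\varphi(P)=PF$ and of $\varphi(P)^{-1}=F^{-1}P^{-1}$ therefore give
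$$(p-1)\lambda_n^-\geq h_n^-,\qquad(p-1)\lambda_m^+\leq h_m^+ .$$
Apply Proposition~\ref{prop:modify} until all gaps are at most $p/(p-1)$. We obtain a stratified lattice $M'$, with invariants $\mu_1\geq\dots\geq\mu_d$, whose gaps are at most those of $M$. The difference $\lambda_m^+-\lambda_n^-$ is a linear combination of the gaps with nonnegative coefficients, so $\mu_m^+-\mu_n^-\leq\lambda_m^+-\lambda_n^-$. Hence, for all $m$ and $n$,
$$\rho(M')=\mu_1-\mu_d\leq\mu_m^+-\mu_n^-+\frac{p}{p-1}\cdot\frac{m+n-2}2\leq\frac1{p-1}\Big(h_m^+-h_n^-+\frac{p(m+n-2)}2\Big).$$
Now apply Proposition~\ref{prop:spread} to $M'$.
\end{proof}

\subsection{Digits}
Step~2 of the next proof is close to a theorem of Abrashkin \cite{Abr21}. He computes ramification from the connection on $D(T)$, assuming that wild inertia acts through a Lie algebra in which all products of $p$ elements vanish. We make no such assumption.

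\begin{prop}\label{prop:digits}
Let $2i<p-1$, and let $T$ be of class \textup{(a)} or \textup{(b)} with $\br(T)>0$. Then $i/(p-1)-\br(T)\in\cD_i$.
\end{prop}

\begin{proof}
By Propositions~\ref{prop:exist} and~\ref{prop:spread}, $\br(T)\leq i/(p-1)$. By Lemma~\ref{lem:small} we may then compute the break over $\cK$. Taking intersections and images of the lattices of Proposition~\ref{prop:exist}, we find a $\theta$--stable lattice $M\subset D(T)$ of height $\leq i$.

\emph{Step 1: a normal form.} Choose a basis with $\theta(P)=-Pa$, as in Proposition~\ref{prop:spread}. Then $F=u^aF_0$, where $F_0=(Pu^a)^{-1}\varphi(P)$ has entries in $k((u^p))$. The height condition gives $v(F_0^{\pm1})>-p$. So $F_0\in\GL_d(k[[u^p]])$, and then all $a_j\leq i$. Put $A=F_0(0)$. The map $B\mapsto F\varphi(B)A^{-1}u^{-a}$ is a contraction of $1+u\Mat_d(k[[u]])$. After changing the basis by its fixed point, we have $F=u^aA$.

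\emph{Step 2: the break.} Put $\omega=PaP^{-1}$ and $c_0=\max\{0,-v(\omega)\}$. We claim that $\br(T)=c_0$. Let $\cL$ be the splitting field and $Y=\tilde PP^{-1}$. Writing $Y^{(p)}$ for the entrywise $p$--th power, we have
$$Y^{(p)}=YH,\qquad H=P(1+S)^aP^{-1}=\sum_{n=0}^i\binom\omega nS^n .$$
For $c\geq c_0$, $c>0$, we have $v_c(H)\geq0$, and hence $v_c(Y)\geq0$. If $c>c_0$, then $v_c(H-1)>0$, so $v_c(Y-1)>0$ by Lemma~\ref{lem:disc}(4). Evaluating at $X_\sigma$ shows that $\Gal(\cL/\cK)^c=1$.

Suppose that $c=c_0>0$ and $\Gal(\cL/\cK)^c=1$. By Lemma~\ref{lem:disc}(1), the reduction $\bar H$ with respect to $v_c$ is a polynomial matrix of degree between $1$ and $i$. From $\bar Y^{(p)}=\bar Y\bar H$ we get $(p-1)\deg\bar Y\leq i$. So $\bar Y=1$ and $\bar H=1$, a contradiction. This proves the claim.

\emph{Step 3: the digits.} We have $\varphi^n(\omega)=P\omega_nP^{-1}$, where $\omega_0=a$ and $\omega_{n+1}=F\varphi(\omega_n)F^{-1}$. Write $\omega_n=u^{-m_n}(N_n+O(u))$ with $0\neq N_n\in\Mat_d(k)$. Then $m_0=0$ and $m_n/p^n\to c_0$. The integers $d_{n+1}=m_{n+1}-pm_n$ satisfy $|d_{n+1}|\leq i$. Thus
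$$\frac i{p-1}-c_0=\sum_{n\geq1}(i-d_n)p^{-n},\qquad 0\leq i-d_n\leq2i.$$

It remains to show that $d_n$ is not eventually equal to $-i$. Grade $\Mat_d(k)$ by giving the $(j,l)$ entry degree $a_j-a_l$. Put $\Psi(N)=A\varphi(N)A^{-1}$. Then
$$\omega_{n+1}=u^{-pm_n}\,u^a\big(\Psi(N_n)+O(u^p)\big)u^{-a}.$$
Since $p-i>i$, the matrix $N_{n+1}$ is the lowest nonzero homogeneous component of $\Psi(N_n)$, and it has degree $-d_{n+1}$. Suppose that $d_l=-i$ for all $l>n$, with $n\geq0$ minimal. No degree exceeds $i$, so $N_l=\Psi(N_{l-1})$ for $l>n$. The injective semilinear map $\Psi$ preserves the span of the $N_l$ with $l>n$, so it is bijective on that span. Hence the span contains $N_n$, and $N_n$ has degree $i$. For $n\geq1$ this contradicts minimality. For $n=0$ it contradicts the fact that $N_0=a$ has degree $0$.
\end{proof}

\section{Representations with prescribed break}\label{sec:real}

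In this section $K$ is $\QQ_p$, replaced when necessary by a finite unramified extension. For a mod $p$ representation $V$, the map $\varphi-1$ is bijective on $V\otimes\mm$. So it is surjective on $V\otimes\Cb/\mm$, with kernel $V$. We denote the connecting homomorphism by
$$\cl\colon(V\otimes\Cb/\mm)^{G_K}\to\mathrm H^1(K,V).$$
An invariant element of $V\otimes\Ob/\mm$ lies in $V^{I}\otimes\overline{\FF}_p$, where $I$ is the inertia group. Its class therefore dies over a finite unramified extension.

\subsection{Crystalline lifts}
A \emph{standard module} is a free $\varphi$--module over $\FF_p[[u]]$ with a basis in which $F=Au^a$. Here $A\in\GL_d(\FF_p)$ and $a=\diag(a_1,\dots,a_d)$, with \emph{exponents} $0\leq a_j\leq p-1$. The next lemma is a form of Fontaine--Laffaille theory \cite{FL}. We need the exponent $p-1$ and an estimate for the Galois action, so we include a proof, modelled on that of Wach \cite{Wach}.

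\begin{lem}\label{lem:FL}
Let $M$ be a standard module. There is a crystalline lattice $\Lambda$ with weights $-a_j$ such that $M$ is a lattice in $D(\Lambda/p)$ and $v(C_g-1)\geq p/(p-1)$ for all $g$. If $\varphi$ is nilpotent on $M/u$, then $\Lambda^I=0$.
\end{lem}

\begin{proof}
Lift $A$ to $\hat A\in\GL_d(\ZZ_p)$. If $p=2$, then $\hat AE^a$ defines a Breuil--Kisin module of height $\leq1$. Every such module comes from a crystalline lattice \cite{Kim,Liu}, and Proposition~\ref{prop:Lip}(1), whose proof works for any $k$, gives the estimate.

Let $p$ be odd. We use the prism $\ZZ_p[[\xi]]$ with $\varphi(\xi)=\xi^p+p$. It is transversal, so it covers the final object of the prismatic site of $\ZZ_p$, and its self--coproducts are transversal \cite[\S2.4]{BL}. Let $B$ be a transversal prism with two maps from $\ZZ_p[[\xi]]$, and let $\xi_1,\xi_2$ be the images of $\xi$. Put $F_l=\hat A\xi_l^a$ and
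$$J=\{b\in B:\varphi^n(b)\in\xi_1^pB\text{ for all }n\geq0\}.$$
For $n\geq1$, the elements $\varphi^n(\xi_1)$ and $\varphi^n(\xi_2)$ are congruent modulo $\xi_1^p$ to the same nonzero integer, and $B/\xi_1^p$ has no $p$--torsion. It follows that $\varphi(\xi_1/\xi_2)\in1+J$, and that
\begin{equation}\label{eq:J}
\xi_1^pb\in J\ \Longrightarrow\ \varphi(b)\in J.
\end{equation}
As $a_j\leq p-1$, the map $Z\mapsto\varphi(F_1ZF_2^{-1})$ therefore preserves $1+\Mat_d(J)$. It takes a difference in $b\Mat_d(J)$ to a difference in $\varphi(\xi_1b)\Mat_d(J)$, so it has a unique fixed point $Z$. Then $C=F_1ZF_2^{-1}$ is the unique matrix with $CF_2=F_1\varphi(C)$ and $\varphi(C)\equiv1\pmod J$. It is invertible, as one sees modulo $\xi_1$. Uniqueness gives the cocycle condition. So $\hat A\xi^a$ defines a prismatic $F$--crystal, and by \cite{BS23} a crystalline lattice $\Lambda$ with weights $-a_j$.

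Choose $\pi'_n\in\oh_\CC$ with $\pi'_0=0$, $\pi'_1=\pi_1$ and $(\pi'_{n+1})^p+p=\pi'_n$. Their reductions modulo $p$ define $\bar\xi\in\Ob$, and $\bar\xi\equiv u\pmod{u^p}$ because $\pi'_1=\pi_1$. The map $\xi\mapsto\bar\xi$ lifts uniquely to a $\delta$--map $\ZZ_p[[\xi]]\to\ainf$. The images of the $\varphi^{-n}(\xi)$ in $\oh_\CC$ satisfy the same recursion as the $\pi'_n$ and agree with them modulo $p$, so they equal the $\pi'_n$. Thus we have a map of prisms.

Evaluating the crystal on $\ainf$ gives a basis of $(\Lambda/p)\otimes\Cb$ with Frobenius matrix $A\bar\xi^a$. In this basis $g$ acts by the reduction of the matrix $C$ attached to $(\xi,g\xi)$. By \eqref{eq:J}, the image of $J\subset\ainf$ in $\Ob$ lies in $\fa^{\geq p^2/(p-1)}$. So $g$ acts by a matrix congruent to $1$ modulo $\fa^{\geq p/(p-1)}$.

Change the basis by the fixed point of the contraction $Z\mapsto A\bar\xi^a\varphi(Z)u^{-a}A^{-1}$ of $1+\Mat_d(\fa^{\geq p-1})$. The Frobenius matrix becomes $F=Au^a$, and we still have $v(C_g-1)\geq p/(p-1)$. For $g\in G_\infty$ we have $C_g=F\varphi(C_g)F^{-1}$. Together with $v(C_g-1)>1$ this forces $C_g=1$. So the new basis spans a copy of $M$ in $D(\Lambda/p)$.

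Finally, let $p$ be arbitrary. By \cite{BS23} over $W(\overline\FF_p)$, a primitive vector of $\Lambda^I$ gives a nonzero $\varphi$--fixed element of $M\otimes\Ob$. There is none if $\varphi$ is nilpotent on $M/u$.
\end{proof}

Write $T(M)=\Lambda/p$. Its break is at most $1$ by Theorem~\ref{thm:polygon}. By Lemma~\ref{lem:small}, $T(M)$ is then functorial and exact in $M$. If the exponents of $M$ are at most $j\leq p-1$, then $M^\vee\otimes\tau_j$ is standard, and $T(M^\vee\otimes\tau_j)=T(M)^\vee(-j)$.

\begin{lem}\label{lem:ext}
Let $M_1,M_2$ be standard modules, put $T_l=T(M_l)$, and let $y\in\Hom(M_2,M_1)$ be given by a matrix over $\FF_p$. Then $y$ is invariant in $\Hom(T_2,T_1)\otimes\Cb/\mm$. The extension with class $\cl(y)$ is $T(M)$, for a standard module $M$ that is an extension of $M_2$ by $M_1$.
\end{lem}

\begin{proof}
Define $M$ by $F=\left(\begin{smallmatrix}1&-y\\0&1\end{smallmatrix}\right)\diag(F_1,F_2)$. Its period matrix has the form $\left(\begin{smallmatrix}1&-z\\0&1\end{smallmatrix}\right)\diag(P_1,P_2)$, with $\varphi(z)-z=y$ in $\Hom(T_2,T_1)\otimes\Cb$. The section $s\colon M_2\to M$ given by the bases equals $s_0-z$, for an $\FF_p$--linear section $s_0\colon T_2\to T(M)$. By Lemma~\ref{lem:FL},
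$$v(gs-s)\geq p/(p-1)+v(P)+v(P_2^{-1})>0.$$
Hence $gz-z\equiv gs_0-s_0\pmod\mm$, which proves both assertions.
\end{proof}

The remaining lifts come from Galois cohomology, by an argument of a familiar kind; compare \cite{GHLS}.

\begin{lem}\label{lem:lift}
Let $\Lambda$ be a crystalline lattice with weights $\leq-j-1$ and $\Lambda(j+1)^I=0$. Over a finite unramified extension, any given extension of $\Lambda/p$ by $\FF_p(-j)$ lifts to a crystalline extension of $\Lambda$ by $\ZZ_p(-j)$.
\end{lem}

\begin{proof}
Put $N=\Lambda^\vee(-j)$. For $K'/K$ finite unramified, $\mathrm H^2(K',N)$ is dual to $\mathrm H^0(K',\Lambda(j+1)\otimes\QQ_p/\ZZ_p)$. These groups all lie in the group of $I$--invariants, which is finite. So corestriction from $K'$ to $K$ vanishes on them if $[K':K]$ is divisible enough. Dually, restriction to $K'$ kills $\mathrm H^2(K,N)$, and the extension class lifts to $\mathrm H^1(K',N)$.

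The weights of $N[1/p]$ are positive, and its $\mathrm H^0$ and $\mathrm H^2$ vanish. By the Euler characteristic formula and \cite[Corollary~3.8.4]{BK}, both $\mathrm H^1$ and $\mathrm H^1_f$ have dimension $[K':\QQ_p]\operatorname{rank}N$. So the lift is crystalline.
\end{proof}

\subsection{The construction}
We first produce periods of prescribed valuation that generate a field of very small break.

\begin{lem}\label{lem:period}
Let $1\leq j\leq p-1$. Let $x=\sum_{l\geq1}x_lp^{-l}$, where the integers $0\leq x_l\leq j$ are eventually periodic and infinitely many are $<j$. Let $\delta>0$, $N\geq1$ and $b\in\{0,1\}$. There is a standard module $M$ with exponents $\leq j$, and a basis vector $e$ of $M$, such that
\begin{enumerate}[(1)]
\item $v(e)=x$ and $\br(T(M))<\delta$;
\item $u^Be=\varphi^N(e^\circ)$ for a basis vector $e^\circ$ and an integer $0\leq B<p^N$ with $B\equiv b\pmod p$;
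\item $\varphi$ is nilpotent on $(M^\vee\otimes\tau_j)/u$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $n\geq1$ and a periodic sequence $(a'_l)_{l\in\ZZ}$ with $a'_l=x_l$ for $l>n$. Choose $n_1>n$ with $x_{n_1}<j$ and $p^{n-n_1}<\delta/2$. Let $f$ be a large multiple of the period. Define an $f$--periodic sequence $(a_l)$ by
$$a_{n_1}=x_{n_1}+1,\qquad a_f=b,\qquad a_l=x_l\ \text{ for the other }l\in[1,f].$$
Put $\lambda_l=\sum_{s\geq1}a_{l+s}p^{-s}$ and $\lambda'_l=\sum_{s\geq1}a'_{l+s}p^{-s}$. Then $\gamma=\lambda_n-\lambda'_n$ equals $p^n(\lambda_0-x)$. It tends to $p^{n-n_1}$ as $f\to\infty$, so $0<\gamma<\delta$ for large $f$.

Let $M$ have the basis $e_l,e'_l$, for $l\in\ZZ/f$, with
$$\varphi(e'_{l-1})=u^{a'_l}e'_l,\qquad\varphi(e_{l-1})=u^{a_l}e_l\ \ (l\neq n),\qquad\varphi(e_{n-1})=u^{a_n}(e_n+e'_n).$$
Take $e=e_0$. For large $f$, (2) holds with $e^\circ=e_{f-N}$ and $B=\sum_{s=0}^{N-1}a_{f-s}p^s$. Property (3) holds because each of the two cycles has an exponent $<j$.

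Put $q=p^f$. Linear forms on $T(M)$ correspond to solutions of these equations in $\cK^{\mathrm{sep}}$. The solutions are $e'_l=\alpha^{p^l}u^{\lambda'_l}$ and $e_l=u^{\lambda_l}y^{p^{l-n}}$ for $n\leq l<n+f$, where
$$\alpha\in\FF_q,\qquad y^q-y=\alpha^{p^n}u^{-\gamma}.$$
Apart from an unramified part, they generate Artin--Schreier extensions of the tame extension $\cK(u^{1/(q-1)})$, of break at most $\gamma$ over $\cK$. By Lemma~\ref{lem:small}, $\br(T(M))\leq\gamma$. The least value of $v(y)$ is $-\gamma/q$. Hence $v(e)=\lambda_0-\gamma/p^n=x$.
\end{proof}

\begin{prop}\label{prop:construct}
Let $x\in\cD_i$ with $x<1$, and put $c=i/(p-1)-x$. Over some finite unramified extension of $\QQ_p$, there is a crystalline lattice $\Lambda$ with weights in $[-i,0]$ such that $\Lambda/p$ has a subrepresentation of break $\Phi(c)$. If $x=0$ and $p\nmid i$, one can take $\Lambda$ of rank $\lfloor i/p\rfloor+2$, with weights $0,-p,\dots,-p\lfloor i/p\rfloor$ and $-i$.
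\end{prop}

\begin{proof}
\emph{Step 1: the extension.} Put $j=\min\{i,p-1\}$ and $\delta=\min\{c,1\}/2$, and choose $N$ with $p^N>i$.

If $i\leq p-1$, split each digit of $x$ into two nearly equal halves, interchanging the halves in alternate periods. This writes $x=x'+x''$, where $x'$ and $x''$ both satisfy the hypothesis of Lemma~\ref{lem:period}. Let $(M',e',B')$ and $(M'',e'',B'')$ be given by that lemma. If $i\geq p$, let $M'$ be the unit module, with $e'=1$ and $B'=0$, and apply the lemma to $x''=x$. In both cases we arrange that $B=B'+B''-i$ is prime to $p$. If $x=0$ and $p\nmid i$, we take the unit module for both $M'$ and $M''$.

Put $T'=T(M')$, $U=T(M'')^\vee(-i)$ and $V=\Hom(U,T')$. The element $y=e'\otimes e''\otimes\tau_{-i}$ of $D(V)$ satisfies
\begin{equation}\label{eq:y}
v(y)=-c,\qquad u^By\in\varphi(D(V)),\qquad\text{and}\qquad\br(V)<\delta .
\end{equation}
Lemmas~\ref{lem:FL} and~\ref{lem:period}(2) give
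$$v\big(ge'-\varepsilon^{-B'\kappa(g)}e'\big)\geq\frac{p^{N+1}}{p-1}-B'>\frac i{p-1},$$
and similarly for $e''$. Therefore $g(y)\equiv\varepsilon^{\beta\kappa(g)}y\pmod\mm$, where $\beta=-B'-B''-i/(p-1)$. Note that $\beta\equiv-B\pmod p$, so $\beta\in\ZZ_p^\times$.

Let $\cP_m$ be the space of functions $\ZZ_p=G_K/G_\infty\to\FF_p$ spanned by $a\mapsto\binom an$ for $0\leq n\leq m$, and put $\cP_{-1}=0$. It is $G_K$--stable, and $\cP_m/\cP_{m-1}\simeq\FF_p(-m)=\FF_p(-pm)$. The function
$$Y\colon\ZZ_p\to V\otimes\Cb/\mm,\qquad Y(a)=\varepsilon^{\beta a}y=\sum_{n\geq0}\binom an(\varepsilon^\beta-1)^ny$$
is $G_K$--equivariant. The terms with $n>m_0=\lfloor(p-1)c/p\rfloor$ vanish. So for $m\geq m_0$ the class $\cl(Y)\in\mathrm H^1(K,\cP_m\otimes V)$ defines an extension
$$0\to\cP_m\otimes T'\to T_m\to U\to0,$$
and $T_{m_0}\subset T_m$.

\emph{Step 2: $\br(T_{m_0})=\Phi(c)$.} For this step we pass to the residue field $\overline\FF_p$. Choose $z\in V\otimes\cK^{\mathrm{sep}}$ with $\varphi(z)-z=y$. Choose $Z\in\cP_{m_0}\otimes V\otimes\Cb/\mm$ with $\varphi(Z)-Z=Y$ and $Z(0)=z$. The extension is given by the cocycle $g\mapsto gZ-Z$.

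Let $\cL$ be generated by the splitting field $\cL_0$ of $V|_{G_\infty}$ and the coordinates $z_l$ of $z$. By \eqref{eq:y}, each coordinate $y_l$ of $y$ is $u^{-B}$ times a $p$--th power in $\cL_0$. For rational $c'\geq c$ we have $p(c'-\br(V))>c'$. Lemma~\ref{lem:disc}(2) therefore gives
\begin{equation}\label{eq:AS}
(\tilde z_l-z_l)^p-(\tilde z_l-z_l)=\tilde y_l-y_l=y_l\,(-BS+S_l),\qquad v_{c'}(S_l)>c'.
\end{equation}

Take $c'=c$, and $l$ with $v(y_l)=-c$. If $\Gal(\cL/\cK)^c$ were trivial, the right side of \eqref{eq:AS} would reduce to a polynomial of degree one, by Lemma~\ref{lem:disc}(1). Such a polynomial is not of the form $f^p-f$. So some $g\in G_\infty^c$ moves $z$, and $(gZ-Z)(0)=gz-z\neq0$. By \eqref{eq:Win}, $\br(T_{m_0})\geq\Phi(c)$.

Now let $c'>c$ and $H=G_K^{\Phi(c')}$. This normal subgroup acts trivially on $T'$ and $U$. For $g\in H$, Lemma~\ref{lem:disc}(3) gives $v(\varepsilon^{\kappa(g)}-1)>pm_0/(p-1)$. So $\kappa(g)$ is divisible by a power $p^s>m_0$. The functions in $\cP_{m_0}$ have period $p^s$, so $(gf)(0)=f(0)$ for all $f\in\cP_{m_0}$. As $H$ is normal and $G_K$ is transitive on $\ZZ_p$, the group $H$ acts trivially on $\cP_{m_0}$.

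The cocycle thus restricts to a $G_K$--equivariant homomorphism $H\to\cP_{m_0}\otimes V$. By \eqref{eq:AS} and Lemma~\ref{lem:disc}(3),(4), we have $gz\equiv z\pmod\mm$ for $g\in H$. So the image of this homomorphism is a $G_K$--stable space of functions vanishing at $0$. It is therefore zero, and $H$ acts trivially on $T_{m_0}$.

\emph{Step 3: the lift.} Put $m=\lfloor i/p\rfloor\geq m_0$. We lift $T_m$. If $i\leq p-1$, then $m=0$, and Lemmas~\ref{lem:ext} and~\ref{lem:FL}, with $M_1=M'$ and $M_2=M''^\vee\otimes\tau_i$, give the lift.

Let $i\geq p$, so that $T'=\FF_p$. The quotient $T_m/\cP_{m-1}$ is the extension of $U$ by $\FF_p(-pm)$ attached to $(\varepsilon^\beta-1)^my$. This element has valuation at least $(pm-i)/(p-1)\geq-1$. By \eqref{eq:nu}, it is congruent to $\beta^me''\otimes\tau_{pm-i}$ modulo $\Ob$. So over a finite unramified extension the class is $\cl(\beta^me''\otimes\tau_{pm-i})$. Put $r=i-p+1$, so that $0\leq pm-r\leq p-1$. Apply Lemma~\ref{lem:ext} with $M_1=\FF_p[[u]]\tau_{pm-r}$ and $M_2=M''^\vee\otimes\tau_{p-1}$. It shows that $(T_m/\cP_{m-1})(r)=T(M)$ for a standard module $M$. By Lemma~\ref{lem:FL}, $T_m/\cP_{m-1}$ has a crystalline lift $\Lambda_m$ with weights in $[-i,-r]$.

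For $n=m-1,\dots,0$, Lemma~\ref{lem:lift} now lifts $T_m/\cP_{n-1}$ to a crystalline extension $\Lambda_n$ of $\Lambda_{n+1}$ by $\ZZ_p(-pn)$. We check its hypothesis. The weights of $\Lambda_{n+1}$ are at most $-pn-2$, which suffices, unless $n=m-1$ and $p\mid i$. In that case $r=pn+1$, and $\Lambda_m(r)$ is the lattice attached to $M$. Moreover $M_1$ has exponent $p-1$, so $\varphi$ is nilpotent on $M/u$ by Lemma~\ref{lem:period}(3). Thus $\Lambda_m(r)^I=0$.

Take $\Lambda=\Lambda_0$. If $M'$ and $M''$ are unit modules, its weights are those stated.
\end{proof}

\subsection{Conclusion}
We return to an arbitrary absolutely unramified field $K$.

\begin{thm}\label{thm:range}
If $T$ is of class \textup{(a)} or \textup{(b)} and $\br(T)>0$, then $\br(T)=\Phi(i/(p-1)-x)$ for some $x\in\cD_i$. Every such number is the break of a representation of class \textup{(a)}.
\end{thm}

\begin{proof}
Propositions~\ref{prop:exist} and~\ref{prop:spread} give $\br(T)\leq\Phi(i/(p-1))$. Since $\Phi$ permutes the positive rational numbers, this proves the first assertion for $2i\geq p-1$. For $2i<p-1$ it is Proposition~\ref{prop:digits}.

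Conversely, let $c=i/(p-1)-x$ with $x\in\cD_i$. If $i\geq p$, replace $i$ by the least integer $i'\geq p-1$ with $c\leq i'/(p-1)$. We may thus assume $x<1$. Proposition~\ref{prop:construct} gives a representation of class (a) and break $\Phi(c)$ over a finite unramified extension of $\QQ_p$. Induce it to $G_{\QQ_p}$ and restrict it to $G_K$. Both operations preserve class (a) and the break.
\end{proof}

\begin{thm}\label{thm:nearsharp}
If $w(h)\geq p+3$, then over some finite unramified extension of $\QQ_p$ there is a crystalline lattice $\Lambda$ of type $\leq h$ with $\br(\Lambda/p)>\Phi\big((w(h)-p-3)/(p-1)\big)$.
\end{thm}

\begin{proof}
We have $w(h)=w^+-w^-$, where $w^+=\min_l(h_l^++p(l-1)/2)$ and $w^-=\max_l(h_l^--p(l-1)/2)$. Let $i=pm+p-1$ be the largest integer of this form with $i\leq w(h)-3$. Put $s=\lceil w^-\rceil+1$ and
$$\Sigma=\{s,\ s+p,\ \dots,\ s+pm,\ s+i\}.$$
Since $w(h)\leq p(d-1)$, the set $\Sigma$ has fewer than $d$ elements. We have $s-1\geq w^-$ and $s+i+1\leq w^+$. So the mean of the $l$ largest elements of $\Sigma$ is at most $h_l^+$, and the mean of the $l$ smallest is at least $h_l^-$.

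Complete $\Sigma$ to a decreasing $d$--tuple $h'$ with the same sum as $h$, by adding entries from a set $\{q,q+1\}$ of consecutive integers. We claim that $h'\preceq h$. Let $H(l)$ and $H'(l)$ be the partial sums of $h$ and $h'$, and let $l_1<l\leq l_2$ be the range where $h'_l\in\{q,q+1\}$. The estimates on the means give $H'(l)\leq H(l)$ for $l\leq l_1$ and for $l\geq l_2$. Suppose that $H(l)<H'(l)$ for some $l$ in between. Then $h_n<h'_n\leq q+1$ for some $l_1<n\leq l$. Hence $h_n\leq q\leq h'_n$ for all $l<n\leq l_2$, and $H(l_2)<H'(l_2)$. This contradiction proves the claim.

By the last assertion of Proposition~\ref{prop:construct} and a Tate twist, there is a crystalline lattice with weights $-\Sigma$ whose reduction has break at least $\Phi(i/(p-1))$. Its direct sum with suitable Tate twists of $\ZZ_p$ has weights $-h'$. Finally, $i>w(h)-p-3$.
\end{proof}

\begin{rem}\label{rem:compare}
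Taking $s=\alpha-1$ in the definition of $\Phi$ gives
$$\Phi\Big(\frac i{p-1}\Big)\leq\alpha-1+\frac{ip}{p^\alpha(p-1)}<\alpha .$$
So the largest break is always smaller than the bound \eqref{eq:Coupek}. It equals Fontaine's value $i/(p-1)$ for $i\leq p$, and is smaller than that for $i>p$.

In the definition of $w(h)$, the choices $m=n=1$ and $m=n=d$ give $w(h)\leq h_1-h_d$ and $w(h)\leq p(d-1)$. The choice $n=1$ gives $w(h)\leq|h|/m+p(m-1)/2$. For $|h|>0$, take $m=\lceil\sqrt{2|h|/p}\,\rceil$ to get $w(h)\leq\sqrt{2p|h|}$; if this $m$ exceeds $d$, the same inequality follows from $w(h)\leq p(d-1)$. For $h=(i,p\lfloor i/p\rfloor,\dots,p,0)$ with $p\nmid i$, Proposition~\ref{prop:construct} shows that $w(h)=i$ and that Theorem~\ref{thm:polygon} is exactly sharp. For these $h$ we have $\sqrt{2p|h|}\leq i+3p/2$, so the constant $2p$ cannot be lowered.
\end{rem}

\begin{pr}
Let $p=5$ and $i=1$. This covers the $5$--torsion of abelian schemes over $\ZZ_5$. The bound \eqref{eq:Coupek} is $1$ and Fontaine's bound is $1/4$. By Theorem~\ref{thm:range}, a nonzero break has the form $1/4-x$, where $x$ has base $5$ digits in $\{0,1,2\}$ and does not end in an infinite string of $2$'s. No such $x$ lies in $[1/10,1/5)$. Hence no break lies in $(1/20,3/20]$. On the other hand, $1/20$ is a break in class (a), and $3/20$ is a limit of such breaks from above.
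\end{pr}

\begin{thebibliography}{GHLS17}

\bibitem[AS02]{AS} A.~Abbes and T.~Saito, \emph{Ramification of local fields with imperfect residue fields}, Amer. J. Math. \textbf{124} (2002), 879--920.

\bibitem[Abr90]{Abr89} V.~Abrashkin, \emph{Modular representations of the Galois group of a local field, and a generalization of the Shafarevich conjecture}, Math. USSR Izv. \textbf{35} (1990).

\bibitem[Abr15]{Abr15} V.~Abrashkin, \emph{Ramification estimate for Fontaine--Laffaille Galois modules}, J. Algebra \textbf{427} (2015), 319--328.

\bibitem[Abr21]{Abr21} V.~Abrashkin, \emph{Ramification filtration and differential forms}, arXiv:2105.11968.

\bibitem[Ax70]{Ax} J.~Ax, \emph{Zeros of polynomials over local fields---the Galois action}, J. Algebra \textbf{15} (1970), 417--428.

\bibitem[BGK26]{BGK} B.~Bhatt, T.~Gee and M.~Kisin, \emph{Reduction modulo $p$ of crystalline Galois representations via $\mu_p$--equivariance}, arXiv:2607.08660.

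\bibitem[BL22]{BL} B.~Bhatt and J.~Lurie, \emph{Absolute prismatic cohomology}, arXiv:2201.06120.

\bibitem[BS22]{BS22} B.~Bhatt and P.~Scholze, \emph{Prisms and prismatic cohomology}, Ann. of Math. (2) \textbf{196} (2022), 1135--1275.

\bibitem[BS23]{BS23} B.~Bhatt and P.~Scholze, \emph{Prismatic $F$--crystals and crystalline Galois representations}, Camb. J. Math. \textbf{11} (2023), 507--562.

\bibitem[BK90]{BK} S.~Bloch and K.~Kato, \emph{$L$--functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I, Birkh\"auser, 1990, 333--400.

\bibitem[Car08]{Car} X.~Caruso, \emph{Conjecture de l'inertie mod\'er\'ee de Serre}, Invent. Math. \textbf{171} (2008), 629--699.

\bibitem[CL11]{CL} X.~Caruso and T.~Liu, \emph{Some bounds for ramification of $p^n$--torsion semi--stable representations}, J. Algebra \textbf{325} (2011), 70--96.

\bibitem[\v{C}ou24]{Cou2} P.~\v{C}oupek, \emph{Ramification bounds via Wach modules and $q$--crystalline cohomology}, arXiv:2410.23453.

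\bibitem[\v{C}ou26]{Cou1} P.~\v{C}oupek, \emph{Crystalline condition for $A_{\mathrm{inf}}$--cohomology and ramification bounds}, Doc. Math. \textbf{31} (2026), 141--195.

\bibitem[Del84]{Del} P.~Deligne, \emph{Les corps locaux de caract\'eristique $p$, limites de corps locaux de caract\'eristique $0$}, Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984, 119--157.

\bibitem[Fon85]{Fon85} J.-M.~Fontaine, \emph{Il n'y a pas de vari\'et\'e ab\'elienne sur $\ZZ$}, Invent. Math. \textbf{81} (1985), 515--538.

\bibitem[Fon90]{Fon90} J.-M.~Fontaine, \emph{Repr\'esentations $p$--adiques des corps locaux I}, The Grothendieck Festschrift II, Birkh\"auser, 1990, 249--309.

\bibitem[Fon93]{Fon93} J.-M.~Fontaine, \emph{Sch\'emas propres et lisses sur $\ZZ$}, Proceedings of the Indo--French Conference on Geometry, Hindustan Book Agency, 1993, 43--56.

\bibitem[FL82]{FL} J.-M.~Fontaine and G.~Laffaille, \emph{Construction de repr\'esentations $p$--adiques}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{15} (1982), 547--608.

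\bibitem[GHLS17]{GHLS} T.~Gee, F.~Herzig, T.~Liu and D.~Savitt, \emph{Potentially crystalline lifts of certain prescribed types}, Doc. Math. \textbf{22} (2017), 397--422.

\bibitem[Hat09]{Hat} S.~Hattori, \emph{On a ramification bound of torsion semi--stable representations over a local field}, J. Number Theory \textbf{129} (2009), 2474--2503.

\bibitem[Kim12]{Kim} W.~Kim, \emph{The classification of $p$--divisible groups over $2$--adic discrete valuation rings}, Math. Res. Lett. \textbf{19} (2012), 121--141.

\bibitem[Kis06]{Kis} M.~Kisin, \emph{Crystalline representations and $F$--crystals}, Algebraic geometry and number theory, Birkh\"auser, 2006, 459--496.

\bibitem[LeB10]{LeB} J.~Le Borgne, \emph{Optimisation du th\'eor\`eme d'Ax--Sen--Tate et application \`a un calcul de cohomologie galoisienne $p$--adique}, Ann. Inst. Fourier \textbf{60} (2010); arXiv:0901.0682.

\bibitem[LL25]{LL} S.~Li and T.~Liu, \emph{Comparison of prismatic cohomology and derived de Rham cohomology}, J. Eur. Math. Soc. \textbf{27} (2025), 183--268.

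\bibitem[Liu13]{Liu} T.~Liu, \emph{The correspondence between Barsotti--Tate groups and Kisin modules when $p=2$}, J. Th\'eor. Nombres Bordeaux \textbf{25} (2013), 661--676.

\bibitem[MW21]{MW} Y.~Min and Y.~Wang, \emph{On the Hodge--Tate crystals over $\oh_K$}, arXiv:2112.10140.

\bibitem[Ser79]{Serre} J.-P.~Serre, \emph{Local fields}, Grad. Texts in Math. \textbf{67}, Springer, 1979.

\bibitem[Wac97]{Wach} N.~Wach, \emph{Repr\'esentations cristallines de torsion}, Compositio Math. \textbf{108} (1997), 185--240.

\bibitem[Win83]{Win} J.-P.~Wintenberger, \emph{Le corps des normes de certaines extensions infinies de corps locaux; applications}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{16} (1983), 59--89.

\end{thebibliography}
\end{document}
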